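\documentclass[reqno,12pt]{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb} 
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bE}{\overline{\mathbb{E}}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Hydrodynamic limit for active Brownian particles]
{Hydrodynamic limit for active Brownian particles
with short-range repulsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

{\small
We study self-propelled Brownian particles in continuous space of
dimension $d\ge2$, at fixed positive density, with a repulsive pair
potential of class $C^2$ and of arbitrary strength.
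For initial laws with entropy of the order of the volume, we prove that
all limit points of the empirical distribution of positions and
orientations solve a cross-diffusion equation whose coefficients are the
equilibrium pressure and self-diffusion coefficient.
The mass current is identified at every density. The full current is
identified at every density at which the pure phases have the same
self-conductivity, in particular whenever the Gibbs measure is unique.
The system is of non-gradient type, but no spectral gap or mixing
condition is used.

}

\section{Introduction and notation}

This paper derives the macroscopic equation for active Brownian particles
that repel each other at distances comparable with the interparticle
spacing. Let $d\ge2$, $v\ge 0$, $D\ge0$ and $T>0$. There are $N$ particles
with positions $x_i$ in the torus $\T_L^d=\R^d/L\mathbb{Z}^d$ and
orientations $\theta_i$ in the unit sphere $\mathbb{S}\subset\R^d$.
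The orientations perform independent Brownian motions with
generator $D\Delta_\theta$, and
\begin{equation}\label{e1.1}
dx_i=-L^2\nabla_iU\,dt+Lv\,\theta_i\,dt+\sqrt2\,L\,dw_i,
\qquad U=\sum_{i<j}V(x_i-x_j),
\end{equation}
where $w_i$ are further independent Wiener processes. In the variable
$u=x/L\in\T^d:=\T_1^d$, an isolated particle has speed $v$ and
diffusivity~$1$. We are interested in the limit as $L\to\infty$ of the
measures
$$
\pi^L_t=L^{-d}\sum_{i=1}^N\delta_{(x_i(t)/L,\,\theta_i(t))},
\qquad t\in[0,T].
$$
Let $\nu_L$ be the probability measure proportional to $e^{-U}dx$.
We impose two conditions.

(C1) $V(x)=V_0(|x|)$ belongs to $C^2(\R^d)$, $V_0=0$ on $[1,\infty)$,
$V_0'<0$ on $(0,1)$, and $V_0''(0)<0$.

(C2) $N\le C_0L^d$, and the entropy of the law of $(x(0),\theta(0))$ relative
to the product of $\nu_L$ and the law of $\theta(0)$ is at most $C_0L^d$.

For instance, (C2) holds if $N\le CL^d$ and the pairs $(x_i(0)/L,\theta_i(0))$
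are independent with a fixed bounded density.

Our main result, Theorem \ref{t5.1}, says that every limit path has the form
$\varrho(t,u)\,q(t,u,d\theta)\,du$, where $q$ is a probability kernel, and
satisfies the following equation. Put $q_c=\int c\,dq$ for a function $c$
on~$\mathbb{S}$. Then
\begin{gather}
\partial_t(\varrho q_c)+\dv J_c=D\varrho\, q_{\Delta c},\label{e1.2}\\
J_c=q_c\bigl(v\varrho q_\theta-\nabla P(\varrho)\bigr)
+\Sigma(\varrho)\bigl(v(q_{c\theta}-q_cq_\theta)-\nabla q_c\bigr).
\label{e1.3}
\end{gather}
Here $P$ is the pressure and $\Sigma(\varrho)/\varrho$ is the self-diffusion
coefficient of the passive system in equilibrium. Thus crowding reduces the
swimming speed relative to the surrounding particles and the self-diffusivity
by exactly the same factor. Formula (\ref{e1.3}) is proved at all densities at
which $\Sigma$ is unambiguously defined; we call them regular. For the
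potentials in Example~\ref{ex5.1} all densities are regular.

Active Brownian particles are a standard model of motility-induced phase
separation \cite{CT}. Their macroscopic equations have been obtained by closure
approximations and formal expansions, see \cite{BLS}, \cite{BBES}. Rigorous
results with short-range interaction concern lattice gases in the same scaling.
A gradient model was treated in \cite{KEBT}. Erignoux \cite{E} proved that the
limit points of an active exclusion process solve an analogue of (\ref{e1.2}),
(\ref{e1.3}), and this was extended to diffusing orientations in \cite{MEJB}.
These two works build on Quastel's theorem on the diffusion of colour \cite{Q}.
They use product invariant measures, a bounded number of particles per site,
and a spectral gap estimate. As far as we know, no hydrodynamic limit has been
proved for the model in continuous space.

None of those three tools is available for (\ref{e1.1}). Already for $v=0$ and
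the total density alone, Varadhan's theorem \cite{V} is one-dimensional. For
$d\ge2$, Butt\`a and Lebowitz \cite{BL} need a smooth solution in the one-phase
region, and Uchiyama \cite{U} assumes an a priori moment bound. The currents
$J_c$ with nonconstant $c$ are moreover of non-gradient type. For such systems
with non-product Gibbs measures, the method of Varadhan and Yau \cite{VY}
requires a mixing condition, even on the lattice.

We work within the entropy method of \cite{GPV}. The starting point is the
square integrability of the logarithmic gradient of the law with respect to the
law itself. In Section 2 we deduce from it that dense clusters exert stress in
all directions, and hence that the virial is uniformly integrable. In Section 3
we show that a particle can be carried along a typical line of macroscopic
length. This rules out thin dense walls and gives local equilibrium. In
Section~4 we describe the closed forms for a tagged particle in an arbitrary
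translation invariant Gibbs state. The equation is derived in Section~5.

Let $B_r$ be the closed ball of radius $r$ centered at the origin. We fix a
smooth nonincreasing function $\chi$ equal to $1$ on $(-\infty,1]$ and to $0$ on
$[2,\infty)$. A configuration $\omega$ is a locally finite collection of points
of~$\R^d$, possibly marked by orientations, and $\omega(B)$ is the number of its
points in~$B$. Configurations carry the vague topology. A function is local if it
depends only on the points in some ball. Put
$$
W(y,\omega)=\sum_{x\in\omega}V(y-x),\quad
W_x=W(x,\omega\setminus x),\quad n_x=\omega(x+B_1).
$$
We write $\nabla V(w)=-k(w)w$. By (C1), the function $k$ is continuous, positive
for $|w|<1$ and zero elsewhere. If a translation invariant law is given and $g_x$
is attached to the points $x\in\omega$ in a translation covariant way, then
$\langle g\rangle$ denotes the mean of $\sum g_x$ per unit volume.

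For $z\ge0$, let $\mathcal{G}(z)$ be the set of translation invariant Gibbs
measures with activity~$z$. These are the translation invariant laws $\mu$
such that
\begin{equation}\label{e1.4}
\E_\mu\sum_{x\in\omega}h(x,\omega\setminus x)
=z\,\E_\mu\int h(x,\omega)e^{-W(x,\omega)}\,dx,\qquad h\ge0 .
\end{equation}
The same identity for marked points, with $dx\,q(d\theta)$ in place of $dx$, means
that the positions have a law in $\mathcal{G}(z)$ and the marks are independent
with law~$q$ (see \cite{NZ}). We use the following classical facts, for which we
refer to \cite{R}, \cite{D19}, and to \cite{Gi} for strict convexity.

(G1) The set $\mathcal{G}(z)$ is nonempty and contains the ergodic components of
its elements. Each $\mu\in\mathcal{G}(z)$ is stochastically dominated by the
Poisson law of intensity~$z$. In particular,
$\E_\mu\exp\sum_x g(x)\le\exp(z\int(e^g-1)\,dx)$ for $g\ge0$.

(G2) The pressure $\mathsf{P}(z)$ increases from $\mathsf{P}(0)=0$ to infinity and
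is strictly convex in $\ln z$. Its subdifferentials $I(z)$ with respect to $\ln z$,
together with $I(0)=\{0\}$, form a partition of $[0,\infty)$. We define $z(\varrho)$ by
$\varrho\in I(z(\varrho))$ and put $P(\varrho)=\mathsf{P}(z(\varrho))$.

(G3) For $\mu\in\mathcal{G}(z)$, the intensity $\varrho_\mu$ lies in $I(z)$, and
$$
\varrho_\mu \mathrm{Id}+\frac12\Bigl\langle\sum_{x'}k(x-x')(x-x')^{\otimes2}
\Bigr\rangle=\mathsf{P}(z)\,\mathrm{Id}.
$$

Both assertions in (G3) follow from the variational principle \cite{D16}: among
translation invariant laws, the functional $\varrho_\mu\ln z+s(\mu)-\mathcal{U}(\mu)$,
where $s$ and $\mathcal{U}$ are the entropy and energy per unit volume, attains its
maximum $\mathsf{P}(z)$ at every $\mu\in\mathcal{G}(z)$. For the first assertion, vary~$z$. For
the second, note that at the image of $\mu$ under a linear map $A$ the functional equals
$$
(\det A)^{-1}\Bigl[\varrho_\mu\ln(z\det A)+s(\mu)
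-\frac12\Bigl\langle\sum_{x'\ne x}V(A(x-x'))\Bigr\rangle\Bigr],
$$
and differentiate at $A=\mathrm{Id}$.

It remains to define $\Sigma$. Let $\mu\in\mathcal{G}(z)$, $z>0$. A \emph{form} is a
measurable family of vectors $\eta=(\eta_0(\omega),(\eta_x(\omega))_{x\in\omega})$ such that
$$
\|\eta\|^2=(\eta,\eta):=z\,\E_\mu\, e^{-W(0,\omega)}|\eta|^2<\infty,
\qquad |\eta|^2:=|\eta_0|^2+\sum_{x\in\omega}|\eta_x|^2 .
$$
The index $0$ refers to a tagged particle added at the origin. A vector $a$ is
identified with the form $(a,0)$. For a function $\varphi(\omega)$ put
$d\varphi=(-\sum_x\nabla_x\varphi,(\nabla_x\varphi)_{x\in\omega})$. We call $\varphi$ a
\emph{test function} if it is bounded, local, smooth in the positions of any given
number of points, vanishes when $\omega(B_1)$ is large, and the components of
$d\varphi$ are uniformly bounded. The self-conductivity is the symmetric matrix
$\Sigma_\mu$ defined by
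\begin{equation}\label{e1.5}
a\cdot\Sigma_\mu a=\inf_\varphi\|a+d\varphi\|^2 .
\end{equation}
Up to the factor $\varrho_\mu$, this is the usual variational formula for the
self-diffusion matrix, see \cite{O}. We have $\E_\mu(d\varphi)_0=0$, so the Cauchy
inequality and (G1) give
$z\exp(-z\int(e^V-1)\,dx)\le\Sigma_\mu\le\varrho_\mu$.

A density $\varrho>0$ is \emph{regular} if $\Sigma_\mu$ is the same for all ergodic
$\mu\in\mathcal{G}(z(\varrho))$. By rotation invariance this matrix is then a multiple
of the identity, and the factor is denoted by $\Sigma(\varrho)$.

\section{Entropy estimates and higher integrability of the virial}

Let $\mathbf{P}_L$ be the law of the process. Let $\mathbf{P}^0_L$ be the law under
which the orientations are distributed as before, while the positions are
independent of them and solve (\ref{e1.1}) with $v=0$ and initial law~$\nu_L$. We
consider vector fields $\Psi=(\Psi_i(t,x,\theta))_{i\le N}$ such that $\Psi_i$ and
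$\nabla_i\Psi_i$ are continuous, and put
$$
\nabla^*\Psi=\sum_i(\nabla_iU\cdot\Psi_i-\dv_i\Psi_i).
$$
Integration by parts gives
$\int(L\nabla^*\Psi-|\Psi|^2)h^2\,d\nu_L\le L^2\int|\nabla h|^2\,d\nu_L$.
Hence the Feynman--Kac bound \cite[Appendix 1, Section 7]{KL}, applied conditionally
on the paths of the orientations, yields
\begin{equation}\label{e2.1}
\E_{\mathbf{P}^0_L}\exp\int_s^t\bigl(L\nabla^*\Psi-|\Psi|^2\bigr)\,d\tau\le1 .
\end{equation}
By It\^o's formula, a function $G(t,x,\theta)$ of class $C^2$ has under $\mathbf{P}_L$
the drift
\begin{equation}\label{e2.2}
\partial_tG+D\sum_i\Delta_{\theta_i}G+Lv\sum_i\theta_i\cdot\nabla_iG
-L^2\nabla^*\nabla G .
\end{equation}
Its martingale part has variance $O(L^{-d})$ provided that
\begin{equation}\label{e2.3}
L|\nabla_iG|+|\nabla_{\theta_i}G|\le CL^{-d}\quad\hbox{for all }i .
\end{equation}

We first reduce the problem to the case of a deterministic limit. Let $\mathcal{M}$
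be the space of finite nonnegative measures on $\T^d\times\mathbb{S}$ with the weak
topology.

\begin{lemma}\label{l2.1}
The laws of $\pi^L$ are tight in $C([0,T],\mathcal{M})$. For almost every path $\pi$
with respect to any of their limit points, there are a constant $C$, a sequence
$L\to\infty$ and probability measures $\mathbf{Q}_L$ such that
$$
\mathbf{Q}_L\le L\,\mathbf{P}_L,\qquad \mathbf{Q}_L\le e^{CL^d}\mathbf{P}^0_L,
\qquad \pi^L\to\pi\ \hbox{ in $\mathbf{Q}_L$-probability.}
$$
\end{lemma}
\begin{proof}
By (C2) and Girsanov's theorem, the entropy of $\mathbf{P}_L$ relative to
$\mathbf{P}^0_L$ is at most $C_0L^d+v^2NT/4$. So the variables
$\mathcal{Z}_L=L^{-d}\ln_+(d\mathbf{P}_L/d\mathbf{P}^0_L)$ have bounded means.

Let $G=L^{-d}\sum_i\phi(x_i/L)c(\theta_i)$ with smooth $\phi$ and $c$. Then (\ref{e2.3})
holds, and all terms in (\ref{e2.2}) but the last are bounded. Let $X_t$ be the time
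integral of the last term. Taking multiples of $\nabla G$ in (\ref{e2.1}), we get
$$
\mathbf{P}^0_L\bigl(|X_t-X_s|>r\sqrt{t-s}\bigr)\le2\exp(-r^2L^d/C).
$$
Therefore the integral of $|X_t-X_s|^4$ over $\{\mathcal{Z}_L\le K\}$ with respect to
$\mathbf{P}_L$ is at most $C(K)(t-s)^2$. Tightness follows from Kolmogorov's criterion.

Pass to a subsequence along which $(\pi^L,\mathcal{Z}_L)$ converges in law, and let
$(\pi,\mathcal{Z})$ be any point of the support of the limit. If $\varepsilon_L\to0$
slowly enough, then $(\pi^L,\mathcal{Z}_L)$ is within distance $\varepsilon_L$ of this
point with probability at least $1/L$. We take for $\mathbf{Q}_L$ the law
$\mathbf{P}_L$ conditioned on this event.
\end{proof}

From now on $\pi$ and $\mathbf{Q}_L$ are fixed, and constants $C$ do not depend on~$L$.
The symbols $\E$ and $\PP$ refer to the following random objects: a uniform time
$t\in[0,T]$, the state at time $t$ under $\mathbf{Q}_L$, and an independent uniform
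point $y\in\T^d_L$. We put $u=y/L$.

For diffusions with finite initial entropy and square integrable drift, the
logarithmic gradient of the law is square integrable with respect to the law; see
\cite{F} and \cite{BRS}. The next lemma is a weak form of this estimate, with the
dependence on $L$ that we need.

\begin{lemma}\label{l2.2}
We have $\E(L^{-d}U)^2\le C$. There are vectors $\xi_i(t,x,\theta)$ such that for all
fields $\Psi$
\begin{equation}\label{e2.4}
\E\,\nabla^*\Psi=\frac1L\,\E\sum_i\xi_i\cdot\Psi_i,\qquad
\E\sum_i|\xi_i|^2\le CL^d .
\end{equation}
If functions $G=G_L$ satisfy {\rm(\ref{e2.3})} and vanish for $t=0$ and $t=T$, then
\begin{equation}\label{e2.5}
\E\Bigl[\partial_tG+D\sum_i\Delta_{\theta_i}G
+L\sum_i(v\theta_i-\xi_i)\cdot\nabla_iG\Bigr]\to0 .
\end{equation}
\end{lemma}
\begin{proof}
By Jensen's inequality, $\int e^U\,d\nu_L\le e^{CL^d}$. Hence
$\PP(U>rL^d)\le e^{(C-r)L^d}$, which gives the first claim. Jensen's inequality and
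(\ref{e2.1}) give $\E(L\nabla^*\Psi-|\Psi|^2)\le CL^d$. Optimizing over multiples of
$\Psi$ we obtain $|L\E\nabla^*\Psi|^2\le CL^d\,\E|\Psi|^2$, and (\ref{e2.4}) follows from
the Riesz theorem. Since $\mathbf{Q}_L\le L\mathbf{P}_L$, the martingale part of $G$ has
second moment $O(L^{1-d})$ under $\mathbf{Q}_L$. Now (\ref{e2.5}) follows from
(\ref{e2.2}) and (\ref{e2.4}).
\end{proof}

In (\ref{e2.4}) the field may depend on $y$, and by approximation it may contain a
bounded Borel factor depending on $(t,y)$.

Let $\omega$ be the periodic marked configuration in $\R^d$ formed by all lifts of the
points $x_i-y$. If $x\in\omega$ is a lift of the $i$th particle, we write $\xi_x=\xi_i$
and $\nabla_x=\nabla_i$, and $\omega^x$ denotes $\omega$ with all lifts of this particle
removed. A summable family $(\Psi_x)_{x\in\omega}$ defines a field $\Psi$ by summation
over lifts. Since $y$ is uniform,
\begin{equation}\label{e2.6}
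\E\sum_{x\in\omega}g(x)(1+|\xi_x|^2)\le C\int g\,dx,\qquad g\ge0 .
\end{equation}
Let $\lambda(x)=\sqrt{1+|x|^2}$ and $\psi=e^{-\lambda}$. For a vector field $a$ on $\R^d$ put
\begin{gather*}
m=\sum_x\psi(x),\qquad M=\sum_{x,x'}\psi(x)V(x-x'),\qquad
\Xi=L^{-2}\sum_x\psi(x)|\xi_x|^2,\\
M_a=\sum_{x,x'}\psi(x)k(x-x')\bigl(a(x)\cdot(x-x')\bigr)^2 ,
\end{gather*}
where the diagonal $x=x'$ is included. Divide $\R^d$ into cubes $Q$ of diameter $1/2$.
Each of the quantities $M$, $\sum\psi(x)n_x$ and $\sum\psi(x)k(x-x')$ is comparable with
$\sum_Q\omega(Q)^2\max_Q\psi$. Hence they are comparable with each other, and
$m^2\le CM$. The mean of $M$ over $y$ is at most $CL^{-d}(N+U)$.

The next estimate expresses the instability of a dense cluster that exerts no stress
in some direction.

\begin{lemma}\label{l2.3}
Let $a$ be a constant unit vector or $a=\nabla\lambda$. For every function $G$ of class
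$C^1$ in the positions,
$$
\E\, G^2M\le C\,\E\Bigl[G^2\Bigl(M_a+m+\Xi+\sum_x\psi(x)n_x(1-|a(x)|^2)\Bigr)
+\sum_x\psi(x)|\nabla_xG|^2\Bigr].
$$
\end{lemma}
\begin{proof}
Put $g_x=a(x)\cdot\nabla_xU$ and $\Psi_x=G^2\psi(x)g_xa(x)$. The vector $(a\cdot\nabla)a$
equals $0$ or $\lambda^{-3}a$. Therefore
\begin{multline*}
\nabla^*\Psi\ge\sum_x\psi(x)\Bigl[G^2g_x^2
-G^2\sum_{x'\ne x}D^2V(x-x')(a(x),a(x))\\
-C|Gg_x|\bigl(|G|+|\nabla_xG|\bigr)\Bigr].
\end{multline*}
We apply (\ref{e2.4}) and absorb the terms linear in $g_x$ into $G^2g_x^2$. This gives
$$
-\E\, G^2\sum_{x'\ne x}\psi(x)D^2V(x-x')(a(x),a(x))
\le C\,\E\Bigl[G^2(m+\Xi)+\sum_x\psi(x)|\nabla_xG|^2\Bigr].
$$
Now $D^2V(w)=-k\,\mathrm{Id}+(V_0''+k)\,w^{\otimes2}/|w|^2$, and the continuous function
$V_0''+k$ vanishes for $w=0$ and for $|w|\ge1$. So for every $\varepsilon>0$ and $|a|\le1$
$$
-D^2V(w)(a,a)\ge k(w)|a|^2-\varepsilon I_{\{|w|\le1\}}-C(\varepsilon)k(w)(a\cdot w)^2 .
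$$
It remains to take $\varepsilon$ small and to use the comparability noted above.
\end{proof}

It follows that a dense cluster cannot border on a large dilute region.

\begin{lemma}\label{l2.4}
There is $r_*$, depending only on $V$ and $d$, with the following property. If $F>0$ is
of class $C^1$ in the positions and $|\nabla_xF|\le\Lambda F$ for all $x$, then
$$
\E\, Fm^2\le C(\Lambda)\,\E\, F\bigl(1+\omega(B_{r_*})^2+\Xi\bigr).
$$
The same holds if $F$ is multiplied by the indicator of a Borel set of pairs $(t,y)$.
\end{lemma}
\begin{proof}
Let $a=\nabla\lambda$. We have $D^2\psi=\psi\,(a^{\otimes2}-D^2\lambda)$ and
$\|D^2\lambda\|\le1/\lambda$. Put $M'=\sum_x\psi(x)n_x/\lambda(x)$. Then
$$
-\sum_x\nabla_xU\cdot\nabla\psi(x)
=\frac12\sum_{x,x'}k(x-x')(x-x')\cdot\bigl(\nabla\psi(x)-\nabla\psi(x')\bigr)
\ge\frac{M_a}{C}-CM' .
$$
Hence (\ref{e2.4}) with $\Psi_x=-F\nabla\psi(x)$ gives
$\E FM_a\le C\,\E FM'+C(\Lambda)\E F(m+\Xi)$.
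Since $1-|a|^2=\lambda^{-2}$, Lemma \ref{l2.3} with $G=\sqrt F$ yields
$$
\E FM\le C_1\E FM'+C(\Lambda)\E F(m+\Xi),
$$
where $C_1$ depends only on $V$ and $d$. For $r_*$ large enough,
$C_1M'\le M/2+C\omega(B_{r_*})^2$. Finally, $C(\Lambda)m\le M/4+C'(\Lambda)$ and
$m^2\le CM$.
\end{proof}

We now prove that the virial does not concentrate. Higher integrability for double
divergence equations with a uniformly elliptic matrix goes back to \cite{FS}. The
duality with a fully nonlinear equation in the last step of the proof follows an idea
from \cite{GRS}.

\begin{theorem}\label{t2.1}
We have $\E M^{1+1/d}\le C$. In particular, for every ball $B$ the variables
$\omega(B)^2$ are uniformly integrable.
\end{theorem}
\begin{proof}
Put $p=1+1/d$. We regard $m$, $M$ and
$$
\sigma=\frac12\sum_{x,x'}k(x-x')(x-x')^{\otimes2}\int_0^1\psi\bigl(x'+s(x-x')\bigr)\,ds
$$
as functions of $y\in\T_L^d$, and write $\|\cdot\|_r$ for the $L^r$-norm with respect to
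the normalized Lebesgue measure. We have $\|\sigma\|\le CM$ pointwise and
$a\cdot\sigma a\ge M_a/C$ for constant~$a$. Moreover,
\begin{equation}\label{e2.7}
\dv_y\sigma=\sum_x\psi(x)\nabla_xU,\qquad \E\|M\|_1^2\le C .
\end{equation}

\emph{Step 1: $\sigma$ is uniformly elliptic outside a small set.}
For a unit vector $a$ put
$G=(1+M)^{1/(2d)}\chi\bigl(KM_a/(1+M)\bigr)$. Since
$|\nabla_xM|+|\nabla_xM_a|\le Cm$ and $d\ge2$, we have
$$
\sum_x\psi(x)|\nabla_xG|^2\le C(K)\,m^3(1+M)^{1/d-2}\le C(K).
$$
Since $M\le CN^2$, we have $G^2\le CL^2$, whence $\E G^2\Xi\le C$. Lemma \ref{l2.3} gives
$$
\E G^2M\le C\,\E G^2\bigl(2K^{-1}(1+M)+\sqrt M\bigr)+C(K).
$$
Fix $K$ large. Since $\E G^2\le\E(1+M)\le C$, we obtain $\E G^2M\le C$. Let $\mathcal{B}$
be the set where $KM_a\le1+M$ for some $a$ from a sufficiently fine finite net in
$\mathbb{S}$. Then, for some~$C_1$,
\begin{equation}\label{e2.8}
\E\|MI_{\mathcal{B}}\|_p^p\le C,\qquad
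C_1^{-1}M\,\mathrm{Id}\le\sigma\le C_1M\,\mathrm{Id}\quad\hbox{outside }\mathcal{B}.
\end{equation}

\emph{Step 2: the function $g=\Delta^{-1}\dv\dv\sigma$ satisfies $\E\|g\|_p^p\le C$.}
Here $\Delta^{-1}$ is the inverse Laplacian on $\T_L^d$, extended by zero to constants.
Let $\beta(s)=s(1+s^2)^{(p-2)/2}$. Then $0<\beta'\le1$ and
$\|\beta(g)\|_{d+1}\le\|g\|_p^{p-1}$. Put
$$
\phi=\Delta^{-1}\beta(g),\qquad \Psi_i=-(\psi*\nabla\phi)(x_i).
$$
By (\ref{e2.7}),
$$
\int_{\T_L^d} g\beta(g)\,dy=-\int_{\T_L^d}\dv\sigma\cdot\nabla\phi\,dy
=\nabla^*\Psi+\sum_i\dv_i\Psi_i .
$$
The Calder\'on--Zygmund and Sobolev inequalities give $|\Psi_i|\le CL\|g\|_p^{p-1}$.
Differentiation of the argument $x_i$ in $\Psi_i$ contributes
$-\int m\Delta\phi\,dy$ to the last sum, which is at most $CL^d\|m\|_2\|g\|_p^{p-1}$.

It remains to differentiate $\phi$ in $x_i$. In the non-normalized space
$L^{3/2}(\T_L^d)$ the norm of $\nabla_i\sigma$ is at most $Cn_i$, where $n_i$ is the
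number of particles within distance $1$ of~$x_i$. So the same is true of
$\beta'(g)\nabla_ig$. The operator $\nabla\Delta^{-1}$ maps this space to $L^r$,
$1/r=2/3-1/d$, with norm independent of $L$ by scaling. Convolution with $\psi$ maps
$L^r$ to~$L^\infty$. Hence this contribution is at most
$C\sum_in_i\le CL^d\|M\|_1$. By (\ref{e2.4}),
$$
\E\|g\|_p^p\le C+C\,\E\Bigl[\|g\|_p^{p-1}\Bigl(\|m\|_2+L^{-d}\sum_i|\xi_i|\Bigr)\Bigr].
$$
The expression in parentheses has bounded second moment and $p\le2$, so Young's
inequality proves the claim.

\emph{Step 3: duality.}
Fix the configuration and rescale $y$ so that the period is~$1$. Let $h\ge0$ be smooth
and periodic with $\|h\|_{d+1}\le1$. In the ball $B_{4d}$ solve Pucci's equation
$$
\min\bigl\{\operatorname{tr}(AD^2f)\colon\ C_1^{-1}\mathrm{Id}\le A\le C_1\mathrm{Id}\bigr\}=h
$$
with zero boundary values. It has a solution of class $C^2$ in the interior, whose norm
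in $W^{2,d+1}(B_{2d})$, and hence in $C^1(B_{2d})$, is bounded by a constant depending
only on $d$ and $C_1$ (see \cite[Chapters 3, 7 and 9]{CC}). Let $\zeta(y)=\chi(|y|/d)$. Then
$$
\int\operatorname{tr}\bigl(\sigma D^2(\zeta f)\bigr)\,dy
=\int g\,\Delta(\zeta f)\,dy\le C\|g\|_p .
$$
By (\ref{e2.8}), the left-hand side is at least
$\int_{[0,1]^d}Mh\,dy-C\|MI_{\mathcal{B}}\|_p-C\|M\|_1$. Taking the supremum over $h$, we
find $\|M\|_p\le C(\|g\|_p+\|MI_{\mathcal{B}}\|_p+\|M\|_1)$. The theorem follows from
(\ref{e2.7}), (\ref{e2.8}) and Step~2.
\end{proof}

\section{Transport along lines and local equilibrium}

Fix $\alpha\in C_0^\infty(\R^d)$ with $\alpha\ge0$ and $\int\alpha\,dx=1$, positive on $B_{r_*}$
and supported in $B_{r_*+1}$. Fix $\kappa>0$ such that
$\sum_x\alpha(x)e^{3W_x}\le Ce^{\kappa m}$ for all configurations. Given a unit vector
$\ee$, put
$$
\alpha_s(x)=\alpha(x-s\ee),\qquad m_s=\sum_x\psi(x-s\ee),\qquad
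R_\ell=\frac1\ell\int_0^\ell e^{\kappa m_s}\,ds .
$$
The quantity $R_\ell$ bounds the mean resistance met by a particle carried along the
segment $[0,\ell\ee]$.

Let $\ell\le L/2$, $c\in C(\mathbb{S})$, and let $H(s,\omega)$ be continuous and piecewise
$C^1$ in~$s$. Apply (\ref{e2.4}) to
$\Psi_x=\ee\,c(\theta_x)e^{W_x}\int_0^\ell H(s,\omega^x)\alpha_s(x)\,ds$. The factor
$e^{W_x}$, which comes from Widom's insertion formula \cite{W}, cancels the force in
$\nabla^*\Psi$. Integrating by parts in $s$, we obtain
\begin{multline}\label{e3.1}
\E\sum_xc(\theta_x)e^{W_x}\Bigl[H(s,\omega^x)\alpha_s(x)\Big|_{s=0}^{s=\ell}
-\int_0^\ell\partial_sH(s,\omega^x)\alpha_s(x)\,ds\Bigr]\\
=\frac1L\,\E\int_0^\ell\sum_xc(\theta_x)e^{W_x}H(s,\omega^x)\alpha_s(x)\,
\ee\cdot\xi_x\,ds .
\end{multline}
Entropy does not control the mean of $e^{\kappa m}$. The following bound in probability
replaces it.

\begin{lemma}\label{l3.1}
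Let $E$ be a Borel set of pairs $(t,u)$. Let $A,Z,r\ge1$, $\delta\le1/2$ and
$\ell=\delta L\ge rZ$. Then
$$
\PP(E,\ R_\ell\ge A)\le16\,\PP(E,\ R_r>Z)+C\delta^2A+C(Z)A^{-3}+CL^{-1}.
$$
\end{lemma}
\begin{proof}
We carry particles back from the first dense spots on the segment to its initial part.
Put
$$
S_s=\frac1\ell\int_0^se^{\kappa m_\tau}\,d\tau,\quad
\Theta_s=\frac{S_s}{A+S_s},\quad F_s=\partial_s(\Theta_s^3),\quad
\zeta=\frac{Z\,I_E}{Z+R_r},\quad \mathcal{T}=\E\, I_E\Theta_\ell^3 .
$$
The derivatives $\nabla_xm_s$ are uniformly bounded, and so is the change of $m_s$ when a
particle is removed. Consequently, on $E$, the logarithms of $S_s$, $A+S_s$, $\Theta_s$,
$F_s$ and $\zeta$ have the same two properties, with constants independent of all
parameters.

Apply (\ref{e3.1}) with $c=1$ and $H=\zeta\,[\Theta_s^3-\Theta_\ell^3\min(s/r,1)]$. This
function vanishes for $s=0$ and $s=\ell$, and
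$$
|H(s,\omega^x)|\le C I_E\Theta_\ell^2\Bigl(\zeta I_{\{s\le r\}}+\frac{A}{A+S_s}\Bigr).
$$
The integral of the square of the last factor against $e^{\kappa m_s}ds$ is at most
$2(rZ+\ell A)\le4\ell A$. By (\ref{e2.6}) and the Cauchy inequality, the right-hand side
of (\ref{e3.1}) is at most $C\delta\sqrt{A\mathcal{T}}$ in absolute value. Next,
$\partial_sH=\zeta F_s-\zeta\Theta_\ell^3r^{-1}I_{\{s<r\}}$ and $\zeta R_r\le Z$. Since
$e^{W_x}\ge1$, we get
$$
\E\int_0^\ell\zeta F_s\,\omega(s\ee+B_{r_*})\,ds\le CZ\mathcal{T}+C\delta\sqrt{A\mathcal{T}} .
$$

Now apply Lemma \ref{l2.4}, with the origin shifted to $s\ee$, to the weight
$\zeta F_s/(1+m_s)$, and integrate in~$s$. We have $\omega(s\ee+B_{r_*})\le Cm_s$. Since
$\int_0^\ell F_s\,ds\le1$, the term containing $\xi$ is at most
$$
CL^{-2}\,\E\sum_x|\xi_x|^2\sup_{0\le s\le\ell}\psi(x-s\ee)\le CL^{-1}.
$$
Therefore
$$
\E\int_0^\ell\zeta F_sm_s\,ds\le C\bigl(Z\mathcal{T}+\delta\sqrt{A\mathcal{T}}+L^{-1}\bigr).
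$$
If $m_s\le K$, then $F_s\le3\Theta_\ell^2e^{\kappa K}/(A\ell)$. In addition, $\zeta\ge1/2$
on $E\cap\{R_r\le Z\}$. Writing $\Theta_\ell^3=\int_0^\ell F_s\,ds$, we obtain
$$
\mathcal{T}\le\PP(E,\ R_r>Z)
+\frac CK\bigl(Z\mathcal{T}+\delta\sqrt{A\mathcal{T}}+L^{-1}\bigr)
+\frac{6e^{\kappa K}}{A}\,\mathcal{T}^{2/3}.
$$
Take $K=4CZ$. Young's inequality gives
$\mathcal{T}\le2\PP(E,R_r>Z)+C\delta^2A+C(Z)A^{-3}+C/L$. Finally, $\Theta_\ell\ge1/2$ when
$R_\ell\ge A$.
\end{proof}

Since $R_1\le e^{Cm}$ is bounded in probability, the lemma with $r=1$ gives, uniformly
in~$\ee$,
\begin{equation}\label{e3.2}
\lim_{A\to\infty}\ \limsup_{\delta\to0}\ \limsup_{L\to\infty}\PP(R_{\delta L}\ge A)=0 .
\end{equation}

Pass to a subsequence along which $(t,u,\omega)$ converges in law, and let $\bE$ denote
expectation in the limit. The law of $(t,u)$ does not depend on $L$, so bounded Borel
factors depending on $(t,u)$ are allowed when passing to the limit. The conditional law
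$\mu_{t,u}$ of $\omega$ is translation invariant, because a fixed shift of $y$ changes $u$
by $O(1/L)$. Below $\langle\,\cdot\,\rangle$ refers to $\mu_{t,u}$ and is a function of $(t,u)$.
By Theorem \ref{t2.1}, for almost all $t$ we have
$\pi_t=\varrho(t,u)q(t,u,d\theta)\,du$, where $\varrho q_c=\langle c\rangle$.

\begin{theorem}\label{t3.1}
For almost all $(t,u)$, the positions under $\mu_{t,u}$ have a law in
$\mathcal{G}(z(\varrho(t,u)))$, and the orientations are independent marks with law
$q(t,u,\cdot)$.
\end{theorem}
\begin{proof}
\emph{Step 1: the ergodic components are Gibbs measures.}
Identity (\ref{e3.1}) is valid for every $\alpha\in C_0^\infty(\R^d)$. Use it with $\ell$ fixed
and $H=h(t,u,\omega)$ bounded, continuous, local, and vanishing when a large ball contains
many points. The right-hand side is $O(1/L)$. Hence, for every $a\in\R^d$,
\begin{equation}\label{e3.3}
\bE\sum_xc(\theta_x)e^{W_x}h(\omega\setminus x)\alpha(x)
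=\bE\sum_xc(\theta_x)e^{W_x}h(\omega\setminus x)\alpha(x-a).
\end{equation}
For $c,\alpha\ge0$ this is an equality of two $\sigma$-finite measures applied to $h$, so it
extends to all Borel $h\ge0$. The ergodic component of $\omega$ is determined by spatial
averages of bounded local functions and does not change when a point is deleted. Thus
(\ref{e3.3}) holds for almost every ergodic component.

Fix such a component. Let $z_c$ be the mean of $\sum c(\theta_x)e^{W_x}$ per unit volume,
where $c\ge0$; a priori it may be infinite. Take $h\ge0$ local and with a cutoff that makes
the left-hand side of (\ref{e3.3}) finite. Average over $a\in B_n$ and let $n\to\infty$. For
distant $x$ we have $h(\omega\setminus x)=h(\omega)$. The ergodic theorem and Fatou's lemma
show first that $z_1<\infty$. The ergodic theorem in $L^1$ then shows that the left-hand
side equals $z_c\int\alpha\,dx$ times the mean of~$h$. This is the marked form of
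(\ref{e1.4}), with activity $z_1$ and with law of marks $c\mapsto z_c/z_1$. If $z_1=0$, the
configuration is empty. We write $\mathbf{z}=\mathbf{z}(\omega)$ for the finite measure
$c\mapsto z_c$.

\emph{Step 2: $\mathbf{z}$ is nearly constant at small macroscopic distances.}
Let $a$ be an independent uniform point of $B_1$, and let $\omega'$ be the configuration seen
from $y+\delta La$. We may assume that $(t,u,a,\omega,\omega')$ converges in law for each
$\delta=1/n$, $n\ge2$. Let $B=B_{r_*+2}$. Let $\Gamma(\omega,\omega')$ be continuous and local,
$|\Gamma|\le1$, and $\Gamma=0$ unless $\omega(B)\le K$ and $\omega'(B)\le K$.

Apply (\ref{e3.1}) with $\ell\ee=\delta La$ and $H=\Gamma\chi(R_\ell/A)$. The right-hand side is
at most $C\delta\sqrt A$. Omitting the factor $\chi$ on the left costs at most
$C(K)\PP(R_\ell\ge A)$. By (\ref{e3.2}),
$$
\Bigl|\bE\sum_{x\in\omega'}c(\theta_x)e^{W_x}\alpha(x)\Gamma(\omega,\omega'\setminus x)
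-\bE\sum_{x\in\omega}c(\theta_x)e^{W_x}\alpha(x)\Gamma(\omega\setminus x,\omega')\Bigr|
\le\varepsilon_K(\delta),
$$
where $\varepsilon_K(\delta)\to0$ as $\delta\to0$, independently of~$\Gamma$. This is a bound in
total variation, so it extends to Borel~$\Gamma$. Put $\mathbf{z}'=\mathbf{z}(\omega')$ and take
$$
\Gamma=\Gamma_0\,I_{\{\omega(B)\le K,\ \omega'(B)\le K\}},\qquad
\Gamma_0=\operatorname{sign}(z_c'-z_c)\,I_{\{z_1\le Z,\ z_1'\le Z\}} .
$$
The variable $\sum e^{W_x}\alpha(x)$ is integrable on $\{z_1\le Z\}$, and the laws of $\omega$
and $\omega'$ do not depend on~$\delta$. So the error made in replacing $\Gamma$ by $\Gamma_0$
tends to zero as $K\to\infty$, uniformly in~$\delta$. The law of $(\omega,\omega')$ and the
function $\Gamma_0$ are invariant under simultaneous translations. Hence the two sums may be
replaced by their spatial averages $z_c'$ and~$z_c$. We conclude that
$\bE\,|z_c'-z_c|I_{\{z_1,z_1'\le Z\}}\to0$. Thus $z_c'-z_c\to0$ in probability as $\delta\to0$.

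\emph{Step 3: identification of $\mathbf{z}$.}
Put $N_c(\omega)=\sum c(\theta_x)\alpha(x)$. Since $\pi^L$ converges to the deterministic path
$\pi$, the conditional expectation of $N_c(\omega')$ given $(t,u,\omega)$ in the limit is the
average of $\varrho q_c(t,\cdot)$ over $u+B_\delta$. The triple $(t,u+\delta a,\omega')$ has the
same law as $(t,u,\omega)$. Multiply by a bounded continuous function of $(t,u,\mathbf{z})$ and
let $\delta\to0$. By Step~2,
$$
\bE\bigl[N_c(\omega)\,\big|\,t,u,\mathbf{z}\bigr]=\varrho q_c(t,u).
$$
For $c=1$ the left-hand side lies in the interval $I(z_1)$ by (G3). Hence
$z_1=z(\varrho(t,u))$ by (G2). For general $c$ and $\varrho>0$, the left-hand side equals
$\varrho z_c/z_1$. Hence $z_c/z_1=q_c$.
\end{proof}

Next we pass to the limit in $\xi$. Let $g_i$ be the value of a bounded continuous local
vector function $g$ of $(t,x_i/L)$, of $\theta_i$, and of the marked configuration seen
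from~$x_i$. By (\ref{e2.4}), the upper limit of $|L^{-d}\E\sum_i\xi_i\cdot g_i|$ is at most
$C(\bE\langle|g|^2\rangle)^{1/2}$. So, along a subsequence, there are translation covariant
vectors $\xi_x(t,u,\omega)$ with $\bE\langle|\xi|^2\rangle\le C$ such that for all these $g$
\begin{equation}\label{e3.4}
L^{-d}\,\E\sum_i\xi_i\cdot g_i\to\bE\langle\xi\cdot g\rangle .
\end{equation}
Then also $\E\,\phi\sum_x\alpha(x)\xi_x\cdot g_x\to\bE\,\phi\langle\xi\cdot g\rangle$ for bounded
Borel $\phi(t,u)$. Indeed, this is clear for continuous $\phi$, and
$\sum_x\alpha(x)|\xi_x|$ is bounded in $L^{4/3}(\PP)$. We write $z=z(\varrho(t,u))$.

\begin{theorem}\label{t3.2}
We have $P(\varrho)\in L^{1+1/d}([0,T]\times\T^d)$ and $\nabla P(\varrho)=\langle\xi\rangle$ in the
sense of distributions. For every $c\in C(\mathbb{S})$ and every coordinate vector $\ee$, the
restriction of $zq_c$ to almost every line parallel to $\ee$ belongs to $W^{1,2}$, and
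\begin{equation}\label{e3.5}
\partial_{\ee}(zq_c)=\ee\cdot\langle c\,e^W\xi\rangle .
\end{equation}
\end{theorem}
\begin{proof}
The integrability of $P(\varrho)$ follows from (G3) and Theorem \ref{t2.1}. For
$\Psi_i=\phi(t,x_i/L)$ with a smooth vector field $\phi$, we have
$$
L\nabla^*\Psi=-\sum_i\operatorname{tr}\Bigl[\nabla\phi(t,x_i/L)\Bigl(\mathrm{Id}
+\frac12\sum_jk(x_i-x_j)(x_i-x_j)^{\otimes2}\Bigr)\Bigr]+O\Bigl(\frac{N+U}{L}\Bigr).
$$
By Theorems \ref{t2.1} and \ref{t3.1} and by (G3), the mean of this expression divided by
$L^d$ tends to $-\bE P(\varrho)\dv\phi$. By (\ref{e2.4}) and (\ref{e3.4}), it also tends to
$\bE\,\phi\cdot\langle\xi\rangle$. This proves the first assertion.

In particular, $P(\varrho)$, and hence $z$, is essentially bounded on almost every line parallel
to~$\ee$. Let $E$ be the union of the lines on which $z\le Z_0$ almost everywhere. It suffices
to prove (\ref{e3.5}) on $E$ for each~$Z_0$.

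We first improve (\ref{e3.2}). Let $Z=2\exp(Z_0\int(e^{\kappa\psi}-1)\,dx)$. For fixed $r$, the
variable $R_r$ is approximated in probability by continuous local functions, uniformly
in~$L$. It is increasing in~$\omega$. So Theorem \ref{t3.1}, (G1) and the ergodic theorem for the
Poisson law give $\lim_{r\to\infty}\limsup_L\PP(E,R_r>Z)=0$. Fix $\delta\le1/2$, put
$\ell=\delta L$, and divide the segment into $n$ equal parts. Since $E$ is invariant under shifts
along $\ee$, Lemma \ref{l3.1} yields
\begin{equation}\label{e3.6}
\limsup_{L\to\infty}\PP(E,\ R_\ell\ge\sqrt n)
\le n\limsup_{L\to\infty}\PP(E,\ R_{\ell/n}\ge\sqrt n)\le\frac{C(Z_0)}{\sqrt n}.
\end{equation}

Let $\phi(t,u)$ be a bounded Borel function vanishing outside $E$. Apply (\ref{e3.1}) with
$$
H=\phi\,\chi(\widetilde R/A),\qquad \widetilde R=R_\ell+e^{\kappa m_0}+e^{\kappa m_\ell}.
$$
For $1\le K<K'$ write $e^W$ as the sum of the three terms
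$$
\min(e^W,K),\qquad \min(e^W,K')-\min(e^W,K),\qquad (e^W-K')_+ .
$$
If $H(\omega^x)\ne0$, then $\widetilde R\le CA$. Hence, by the choice of $\kappa$, the third term
contributes at most $C(A)/\sqrt{K'}$ to either side of (\ref{e3.1}). The second term is bounded
and continuous, and $\langle e^{3W}\rangle\le C(Z_0)$ on $E$ by (\ref{e1.4}) and (G1). By the Cauchy
inequality, its contribution is at most $C(Z_0)/\sqrt K$ in the limit $L\to\infty$. In the first
term we may omit $\chi$, and by (\ref{e3.6}) the upper limit of the error tends to zero as
$A\to\infty$. Letting $L$, $K'$, $A$ and $K$ tend to infinity in this order, we obtain
$$
\bE\,\phi\,\bigl[(zq_c)(t,u+\delta\ee)-(zq_c)(t,u)\bigr]
=\bE\,\phi\int_0^\delta\ee\cdot\langle c\,e^W\xi\rangle(t,u+s\ee)\,ds .
$$
The function $\langle c\,e^W\xi\rangle$ is square integrable on $E$. Since $\phi$ and $\delta$ are
arbitrary, the proof is complete.
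\end{proof}

\section{Closed forms for a tagged particle}

In this section $\mu\in\mathcal{G}(z)$, $z>0$, is fixed, configurations are unmarked, and $\E$
refers to~$\mu$. For a form $\eta$ and $y\in\R^d$ we define $\eta(y,\omega)$ by placing the tagged
particle at~$y$:
$$
\eta_0(y,\omega)=\eta_0(\omega-y),\qquad \eta_x(y,\omega)=\eta_{x-y}(\omega-y).
$$
We call $\eta$ \emph{closed} if, for almost every $\omega$, the vector field
\begin{equation}\label{e4.1}
(y,x)\mapsto\bigl(\eta_0(y,\omega\cup x),\ \eta_x(y,\omega\cup x)\bigr)
\end{equation}
is a gradient on $\R^{2d}$. By (\ref{e1.4}), this field is locally square integrable. Let
$\mathcal{E}$ be the closure of the space of forms $d\varphi$, where $\varphi$ is a test function.

Let $\mathcal{H}$ be the space of all families $\eta(y,\omega)$, not necessarily covariant, with
finite norm for the inner product
$$
[\eta,\eta']=\int\E\, e^{-W(y,\omega)}\,\eta(y,\omega)\cdot\eta'(y,\omega)\,dy .
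$$
We say that a function $\Phi(y,\omega)$ has gradient $\nabla\Phi=\eta$ if, for almost every $\omega$,
the field (\ref{e4.1}) is the Sobolev gradient of $(y,x)\mapsto\Phi(y,\omega\cup x)$.

The main point is to approximate nonlocal functions by local ones; for related density questions
see \cite{KOT}. Conditioning on a ball produces boundary terms. We reveal the points at random times
instead, and bound the errors by the jumps of a martingale. This device is in the spirit of the
localization schemes of \cite{CE}.

\begin{lemma}\label{l4.1}
Let $j$ be a form orthogonal to $\mathcal{E}$. Let $\Phi$ be bounded, vanish for $|y|>r_0$, and have
a gradient in~$\mathcal{H}$. Then $[j,\nabla\Phi]=0$.
\end{lemma}
\begin{proof}
Attach independent standard exponential variables $\tau_x$ to the points of~$\omega$. For $r>r_0+2$
let $\gamma=\gamma_r=\{x\in\omega\colon|x|\le r+\tau_x\}$. This is a finite set, which contains a given
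point $x\in\omega$ with probability $p(x)=\min(1,e^{r-|x|})$. Throughout the proof $|y|\le r_0+1$,
so $W(y,\omega)=W(y,\gamma)$. Put
$$
\mathsf{w}_\gamma(\omega')=\prod_{x'\in\omega'}(1-p(x'))\,e^{-W(x',\gamma)} .
$$
Iterating (\ref{e1.4}), we see that the conditional law of $\omega\setminus\gamma$ given $\gamma$ is
proportional to $\mathsf{w}_\gamma\,\mu$. We also see that the law of $\gamma$ has density
$z^ne^{-U(\gamma)}\,\E\mathsf{w}_\gamma\prod_{x\in\gamma}p(x)/n!$ on $n$-point sets. By (G1), for each
$n$ this density is comparable with $\prod p(x)$.

Let $G(y,\gamma)$ be a bounded function that vanishes for $|y|>r_0$. Suppose that it is locally
Sobolev on $n$-point sets for each $n$, and that $\int\E\, e^{-W}|\nabla G|^2dy<\infty$. Put
$D_xG=G(y,\gamma\cup x)-G(y,\gamma\setminus x)$ and define $\mathcal{D}G\in\mathcal{H}$ by
\begin{equation}\label{e4.2}
(\mathcal{D}G)_0=\E[\nabla_yG\,|\,\omega],\qquad
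(\mathcal{D}G)_x=\E\bigl[I_{\{x\in\gamma\}}\nabla_xG+\nabla p(x)D_xG\,\big|\,\omega\bigr].
\end{equation}
For smooth $G$ and $p$, this is the gradient of $\widehat G=\E[G\,|\,\omega]$.

\emph{Step 1: $[j,\mathcal{D}G]=0$.}
The map $\mathcal{D}$ is continuous under bounded almost everywhere convergence of $G$ combined with
convergence of the gradients in the norm above. Truncating the number of points, cutting off and
mollifying, we may assume that $G$ is smooth, compactly supported with $|y|\le r_0+1$, and zero
when $\gamma$ has many points. Now replace $p$ in (\ref{e4.2}), including in the law of $\gamma$, by
smooth compactly supported $p_n\in[0,1]$ such that $p_n+|\nabla p_n|\le Cp$ and
$(p_n,\nabla p_n)\to(p,\nabla p)$ almost everywhere. The components of $\mathcal{D}G$ converge, and
the $x$-component is dominated by $Cp(x)$.

So it suffices to show that $[j,\nabla\widehat G]=0$ when $\widehat G$ is bounded, smooth, local, and
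has a gradient with bounded components. Multiplying by
$\chi\bigl(n^{-1}\sum_x\chi(|x|/r)\bigr)$ and letting $n\to\infty$, we may also assume that
$\widehat G$ vanishes when $\omega(B_r)$ is large. Then
$\varphi(\omega)=\int\widehat G(y,\omega+y)\,dy$ is a test function. By translation invariance,
$z[j,\nabla\widehat G]=(j,d\varphi)=0$.

\emph{Step 2: approximation of $\nabla\Phi$.}
Let
$$
G(y,\gamma)=G_r(y,\gamma)=\E[\Phi\,|\,\gamma]
=\frac{\int\mathsf{w}_\gamma(\omega')\Phi(y,\gamma\cup\omega')\,\mu(d\omega')}
{\int\mathsf{w}_\gamma(\omega')\,\mu(d\omega')} .
$$
Differentiating this formula, we get $\nabla_yG=\E[\nabla_y\Phi|\gamma]$ and, for $x\in\gamma$,
$$
\nabla_xG=\E[\nabla_x\Phi\,|\,\gamma]-b_x,\qquad
b_x=\E\Bigl[(\Phi-G)\sum_{x'\in\omega\setminus\gamma}\nabla V(x-x')\,\Big|\,\gamma\Bigr].
$$
Apply (\ref{e1.4}) to the sum over $x'$. This gives
$$
b_x=\int\nabla V(x-x')\,D_{x'}G\;\iota(x')\,dx',\qquad
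\iota(x')=z(1-p(x'))e^{-W(x',\gamma)}\frac{\E\mathsf{w}_{\gamma\cup x'}}{\E\mathsf{w}_\gamma},
$$
where $\iota$ is the conditional intensity of $\omega\setminus\gamma$. Since $\iota\le z$,
$$
|b_x|^2\le C\,\E\Bigl[\sum_{x'\in\omega\setminus\gamma,\ |x'-x|\le1}|D_{x'}G|^2\,\Big|\,\gamma\Bigr].
$$
In particular, Step 1 applies to $G$.

Write $\mathcal{D}G=\mathcal{C}_r\nabla\Phi+\mathcal{R}_r$, where $\mathcal{R}_r$ collects the terms
containing $b_x$ and $\nabla p$. The operator $\mathcal{C}_r$ is a composition of conditional
expectations, so it is a contraction on the elements of $\mathcal{H}$ supported in $|y|\le r_0$. It
fixes those elements that depend only on $\omega\cap B_r$ and have no components outside~$B_r$. Hence
$\mathcal{C}_r\nabla\Phi\to\nabla\Phi$ as $r\to\infty$.

To estimate $\mathcal{R}_r$, note that
$|\E[I_{\{x\in\gamma\}}b_x|\omega]|^2\le p(x)\E[I_{\{x\in\gamma\}}|b_x|^2|\omega]$, that $p(x)\le Cp(x')$
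for $|x-x'|\le1$, and that $|\nabla p|=pI_{\{|x|>r\}}$. All points of $\omega\setminus\gamma$ lie
outside~$B_r$. Therefore
$$
[\mathcal{R}_r,\mathcal{R}_r]\le C\int\E\sum_{x\in\omega,\,|x|>r}p(x)\,n_x|D_xG|^2\,dy
\le C\sqrt r\,\mathcal{Q}(r)+o(1),
$$
where
$$
\mathcal{Q}(r)=\int\E\sum_{x\in\omega,\,|x|>r}p(x)|D_xG_r|^2\,dy .
$$
The term $o(1)$ accounts for the points with $n_x>\sqrt r$, by the Poisson bound (G1).

Given $\gamma_r$, the times at which its points were revealed are independent of
$\omega\setminus\gamma_r$. So for each $y$ the process $G_r(y,\gamma_r)$ is a bounded martingale in~$r$.
The time at which a point $x$ is revealed has density $p(x)I_{\{r<|x|\}}$ in the variable $r$, and at
that time the martingale jumps by $D_xG_r$. The expected sum of the squared jumps is at most
$\sup\Phi^2$. Thus $\int^\infty\mathcal{Q}(r)\,dr<\infty$, and $\sqrt r\,\mathcal{Q}(r)\to0$ along some
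sequence. Along this sequence $\mathcal{D}G_r\to\nabla\Phi$, and the lemma follows from Step~1.
\end{proof}

Let $\mathcal{I}$ be the $\sigma$-algebra of translation invariant events. We regard
$\mathcal{I}$-measurable functions as functions of the ergodic component, so they do not change when a
point is added.

\begin{theorem}\label{t4.1}
Let $\eta$ be a closed form and $b=\E[\eta_0\,|\,\mathcal{I}]$. Then $\eta-b\in\mathcal{E}$.
\end{theorem}
\begin{proof}
By (G1), $\E[e^{W(0,\omega)}|\mathcal{I}]\le K/2$ for some constant $K$. Hence $\eta_0\in L^1(\mu)$,
$b\in L^2(\mu)$, and $b$ is a closed form. So we may assume that $b=0$. We have to show that
$(j,\eta)=0$ for every $j\perp\mathcal{E}$.

Let $g(y,\omega)$ be the function with $\nabla_yg=\eta_0(y,\omega)$ and with zero mean over
$y\in B_R$. Since $\eta$ is closed, $\nabla g=\eta-\bar\eta$, where $\bar\eta_0=0$ and
$\bar\eta_x(\omega)$ is the mean of $\eta_x(y,\omega)$ over $y\in B_R$. By the ergodic theorem, almost
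surely $\eta_0(R\,\cdot,\omega)\to0$ weakly in $L^1(B_1)$ as $R\to\infty$. By the Poincar\'e inequality
and the compact embedding, $g(R\,\cdot,\omega)/R\to0$ in $L^1(B_1)$. This is the usual sublinearity of
correctors, see \cite{JKO}. Put
$$
\zeta(\omega)=\chi\Bigl(\frac1{K|B_R|}\int_{B_R}e^{W(y,\omega)}\,dy\Bigr).
$$
Then $\zeta\to1$ almost surely, and $\E|\nabla\zeta|^2\le CR^{-d}$ by (G1). By the Cauchy inequality,
$\E\,\zeta^2|\bar\eta|^2\le C\|\eta\|^2$ for every form~$\eta$. If $\eta$ has bounded components and
$\eta_x=0$ for large $|x|$, then $\E|\bar\eta|^2=O(R^{-d})$. Such forms are dense, so
$\E\,\zeta^2|\bar\eta|^2\to0$ for every form.

Let $\phi$ be smooth, supported in $B_1$, with $\int\phi\,dy=1$. Lemma \ref{l4.1} applies to
$\Phi=\phi(y/R)\,\zeta\,R\tanh(g/R)$, whose gradient is
$$
\frac{\phi(y/R)\,\zeta}{\cosh^2(g/R)}\,(\eta-\bar\eta)
+\tanh(g/R)\bigl(\zeta\,(\nabla\phi)(y/R)+\phi(y/R)\,R\nabla\zeta\bigr).
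$$
Let $y$ be uniform in $B_R$. The variables $e^{-W}|j|^2$ and $e^{-W}|\eta|^2$ at $(y,\omega)$ have fixed
integrable distributions, and $g/R\to0$ in probability. Moreover, $R^2\E|\nabla\zeta|^2\le C$ because
$d\ge2$. Hence $0=zR^{-d}[j,\nabla\Phi]\to(j,\eta)$.
\end{proof}

In particular, the infimum in (\ref{e1.5}) does not change if one admits all bounded smooth local
$\varphi$ with $\|d\varphi\|<\infty$.

\section{The hydrodynamic equation}

We can now prove the main result.

\begin{theorem}\label{t5.1}
Let $d\ge2$ and assume {\rm(C1)} and {\rm(C2)}. The laws of $\pi^L$ are tight in
$C([0,T],\mathcal{M})$. Each of their limit points is concentrated on paths such that
$\pi_t=\varrho(t,u)q(t,u,d\theta)\,du$ for almost all $t$ and the following holds for every
$c\in C^2(\mathbb{S})$.

{\rm(i)} $P(\varrho)\in L^{1+1/d}$ and $|\nabla P(\varrho)|^2/\varrho\in L^1$ on $[0,T]\times\T^d$.

{\rm(ii)} The functions $z(\varrho)$ and $z(\varrho)q_c$ belong to $W^{1,2}$ on almost every line parallel
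to a coordinate axis of $\T^d$. In particular, $\nabla q_c$ is defined almost everywhere on
$\{\varrho>0\}$.

{\rm(iii)} Equation {\rm(\ref{e1.2})} holds in the sense of distributions on $(0,T)\times\T^d$, where
$J_c=0$ on $\{\varrho=0\}$, $|J_c|^2/\varrho\in L^1$, and $J_1=v\varrho q_\theta-\nabla P(\varrho)$.

{\rm(iv)} The current $J_c$ is given by {\rm(\ref{e1.3})} at almost every point at which the density
$\varrho(t,u)$ is regular.
\end{theorem}
\begin{proof}
By Lemma \ref{l2.1}, it suffices to consider the path $\pi$ fixed in Section~2. Assertions (i) and (ii)
follow from Theorem \ref{t3.2} and the inequality $|\langle\xi\rangle|^2\le\varrho\langle|\xi|^2\rangle$.
Let $\phi\in C_0^\infty((0,T)\times\T^d)$. Applying (\ref{e2.5}) and (\ref{e3.4}) to
$G=L^{-d}\sum_i\phi(t,x_i/L)c(\theta_i)$, we obtain (\ref{e1.2}) with
\begin{equation}\label{e5.1}
J_c=\langle c\,(v\theta-\xi)\rangle .
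\end{equation}
This gives (iii).

To prove (iv), consider $(t,u)$ with $\varrho>0$. Let $\mu\in\mathcal{G}(z)$ be the law of the positions
under $\mu_{t,u}$, and put $\tilde c=c-q_c$. Given $\omega$, mark the points of $\omega\cup\{0\}$
independently with law $q$, and denote the mean over the marks by~$\E_q$. Define
$$
\eta_x(\omega)=\E_q\bigl[\tilde c(\theta_0)\,\xi_x\bigr],\qquad x\in\omega\cup\{0\},
$$
where $\xi_x$ is evaluated in the marked configuration $\omega\cup\{0\}$. The variables
$\tilde c(\theta_{x'})$ attached to different points are orthogonal. So Bessel's inequality gives, for
every point $x$ of a configuration,
$$
\sum_{x'}\bigl|\E_q[\tilde c(\theta_{x'})\xi_x]\bigr|^2\le C\,\E_q|\xi_x|^2 .
$$
In a mean per unit volume of a sum over pairs, the roles of $x$ and $x'$ may be exchanged. By
(\ref{e1.4}) we get $\|\eta\|^2\le C\langle|\xi|^2\rangle$, so $\eta$ is a form for almost all $(t,u)$. Put
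$$
a_c=v(q_{c\theta}-q_cq_\theta),\qquad j=a_c-\eta .
$$
Then $j_x=\E_q[\tilde c(\theta_0)(v\theta_x-\xi_x)]$ for all $x\in\omega\cup\{0\}$. By (\ref{e5.1}),
(\ref{e3.5}) and (\ref{e1.4}), for $a\in\R^d$,
\begin{equation}\label{e5.2}
(j,a)=a\cdot(J_c-q_cJ_1),\qquad
\E_\mu\eta_0=z^{-1}\langle\tilde c\,e^W\xi\rangle=\nabla q_c .
\end{equation}

In the next two steps we derive identities that are linear in $c$. We use them for $c$ and for~$1$, and
hence for~$\tilde c$. Countably many choices of the auxiliary functions suffice. For test functions this
is because, on a bounded window, every Gibbs measure has a bounded density with respect to the Poisson
law with the same activity. So the identities hold simultaneously for almost all $(t,u)$.

\emph{Step 1: $\eta$ is closed.}
Let $X=(X^1,X^2)$ be a smooth compactly supported vector field on $\R^{2d}$ with zero divergence. Let $h$
be a bounded continuous local function of the positions that vanishes when a large ball contains many
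points. To each ordered pair of distinct points $x,x'$ of the periodic configuration assign the field
with two components, at $x$ and at $x'$, given by
$$
\phi(t,u)\,c(\theta_x)\,h(\omega\setminus\{x,x'\})\,e^{W_x+W_{x'}-V(x-x')}\,X(x,x').
$$
Its product with $e^{-U}$ has zero divergence. Thus the sum $\Psi$ of these fields satisfies
$\nabla^*\Psi=0$, and $\E\sum_x\xi_x\cdot\Psi_x=0$ by (\ref{e2.4}). The components of $\Psi$ are bounded,
continuous and local. We integrate in $y$, pass to the limit by (\ref{e3.4}), and use (\ref{e1.4}) twice.
This gives
$$
\E_\mu\, h(\omega)\iint\bigl[\eta_0(x,\omega\cup x')\cdot X^1(x,x')
+\eta_{x'}(x,\omega\cup x')\cdot X^2(x,x')\bigr]\,dx\,dx'=0 .
$$
So, for almost every $\omega$, the field (\ref{e4.1}) is orthogonal to all smooth compactly supported
fields with zero divergence. Hence it is a gradient.

\emph{Step 2: $j\perp\mathcal{E}$.}
Let $\varphi$ be a test function, let $\omega_i$ be the configuration of the other particles seen
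from~$x_i$, and put
$$
G=L^{-d-1}\sum_i\phi(t,x_i/L)\,c(\theta_i)\,\varphi(\omega_i).
$$
Since $\varphi$ vanishes when the unit ball contains many points, only boundedly many terms contribute to
each $\nabla_lG$. Hence (\ref{e2.3}) holds. In (\ref{e2.5}), the terms with derivatives of $\phi$ or $c$
are $O(1/L)$. What remains is
$$
L^{-d}\,\E\sum_{i,l}\phi(t,x_i/L)\,c(\theta_i)\,(v\theta_l-\xi_l)\cdot\nabla_l[\varphi(\omega_i)]\to0 .
$$
For $l=i$ the last gradient is $(d\varphi)_0$. We pass to the limit by (\ref{e3.4}), exchange the roles of
the two particles, and use (\ref{e1.4}). The result is $(j,d\varphi)=0$.

\emph{Step 3: conclusion.}
Let $b=\E_\mu[\eta_0|\mathcal{I}]$. By Theorem \ref{t4.1} and Step 1, $j-(a_c-b)\in\mathcal{E}$. Taking a
rapidly convergent approximating sequence, we see that this also holds for almost every ergodic component
$\mu'$ of~$\mu$.

If $h$ is bounded and $\mathcal{I}$-measurable, then the form $h\,d\varphi$ is closed, and
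$\E_\mu[h\,(d\varphi)_0|\mathcal{I}]=0$. By Theorem \ref{t4.1} and Step 2, $(j,h\,d\varphi)=0$. Hence
$j\perp\mathcal{E}$ for almost every $\mu'$ as well.

So, for almost every $\mu'$, the form $j$ is the orthogonal projection of the constant vector $a_c-b$ onto
$\mathcal{E}^\perp$. By (\ref{e1.5}), its inner product with $a$ is $a\cdot\Sigma_{\mu'}(a_c-b)$. If
$\varrho$ is regular, then $\Sigma_{\mu'}=\Sigma(\varrho)\,\mathrm{Id}$. Averaging over $\mu'$ and using
(\ref{e5.2}), we obtain
$$
J_c-q_cJ_1=\Sigma(\varrho)(a_c-\nabla q_c),
$$
which is (\ref{e1.3}).
\end{proof}

\begin{remark}
{\rm
(i) The limit paths are continuous, so $\pi_0$ is the limit of the initial empirical measures.
Like the lattice theorem of \cite{E}, Theorem \ref{t5.1} describes all limit points. We do not prove
uniqueness for (\ref{e1.2}), (\ref{e1.3}). Condition (C1) excludes hard cores and singular potentials.

(ii) At a density that is not regular, the current should depend on how the phases are arranged, and we
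do not expect a closed equation for $\varrho$ and $q$ alone.

(iii) The case $D=0$ is allowed, and the initial orientations need not have a density. With two opposite
orientations the theorem covers binary mixtures driven in opposite directions. With $v=D=0$ it gives the
equation for the diffusion of colour.
}\end{remark}

\begin{example}\label{ex5.1}
{\rm
For every $V$ satisfying (C1), the Gibbs measure is unique at small activity \cite{R}, so all small
densities are regular. There are also potentials for which every density is regular. It is proved in
\cite[Corollary 1.3]{GJ} that the Gibbs measure is unique at all activities if $V\ge0$ decays
exponentially and the Fourier transform of $1-e^{-V}$ is nonnegative. For $d=2,3$ take
$$
V(x)=-\ln\bigl(1-\beta\,(1-|x|)_+^4(1+4|x|)\bigr),\qquad 0<\beta<1 .
$$
The function $(1-|x|)_+^4(1+4|x|)$ is positive definite \cite{We}, and its radial derivative is
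$-20r(1-r)_+^3$. Hence this result applies and (C1) holds. The height $V(0)$ can be arbitrarily large.
For these potentials, for all $v$, $D$ and $T$, and for all initial laws satisfying (C2), every limit path
solves the closed system (\ref{e1.2}), (\ref{e1.3}) on the whole of $(0,T)\times\T^d$.
}\end{example}

\end{document}
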